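# Maximum Likelihood and the Threshold for Learning a Sparse Stochastic Block Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the parameters of a stochastic block model can be estimated from one graph of bounded average degree. The answer is governed by the edge density above which every two communities can be told apart better than by chance. Above this density, the maximum likelihood estimator converges at the rate $n^{-1/2}$, and a penalized version finds the number of communities. Below it, no estimator is consistent. The result holds for any number of communities, any proportions and any positive connectivity matrix. Apart from the critical density itself, this answers the information-theoretic part of Abbe's question on learning the general sparse block model. For the symmetric model, it confirms the prediction of Decelle, Krzakala, Moore and Zdeborová that maximum likelihood succeeds throughout the detectable phase.

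**Keywords:** community detection, marginal likelihood, parameter estimation, phase transition.

## 1. Introduction

In the sparse stochastic block model (SBM), labels $\sigma_1,\dots,\sigma_n$ are drawn independently from a distribution $\pi$ on $[q]$. Given the labels, the edges of a graph $G$ on $[n]$ appear independently, with
$$\mathbb P(uv\in G\mid\sigma)=Q(\sigma_u,\sigma_v)/n. \tag{1}$$
The symmetric matrix $Q$ does not depend on $n$. We observe only $G$, and wish to estimate $\theta=(\pi,Q)$. The natural estimator maximizes the marginal likelihood
$$m_\theta(G)=\sum_{\sigma\in[q]^n}\prod_u\pi(\sigma_u)\prod_{uv\in G}\frac{Q(\sigma_u,\sigma_v)}n\prod_{uv\notin G}\Big(1-\frac{Q(\sigma_u,\sigma_v)}n\Big). \tag{2}$$

When degrees diverge, one can recover almost all labels and then count edges. In (1), a positive fraction of the labels is always lost. If the communities have equal expected degrees, typical neighbourhoods also look like those of an Erdős–Rényi graph. Decelle et al. (2011) predicted by the cavity method that maximizing (2) nevertheless recovers $\theta$ when the communities are detectable. Abbe (2018) lists as an open problem the conditions under which a general $(\pi,Q)$ can be learned, information-theoretically or efficiently.

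Our starting point is the analysis of empirical Bayes regression by Mukherjee, Sen and Sen (2023), where the marginal likelihood is likewise an intractable partition function. They prove consistency without finding its limit. They control the likelihood on a net through the law of the latent variables. They then separate the net points from the truth by randomizing the data until it has a product structure. We follow this plan, with a random splitting of the edges in place of their splitting and addition of Gaussian noise. The matching impossibility result needs a separate argument.

Let $t_*(\theta)$ be the least factor by which $Q$ must be multiplied for every two communities to become weakly distinguishable (Definition 1). Our conclusions are as follows.

- (i) *Above the threshold.* If $t_*<1$, the maximum likelihood estimator (MLE) is $\sqrt n$-consistent (Theorem 1).
- (ii) *Below the threshold.* If $t_*>1$, no estimator is consistent on a neighbourhood of $\theta$ (Theorem 2).
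- (iii) *Learning and detection.* For the symmetric model, and for almost every model with equal degrees, $t_*$ is the weak recovery threshold (Corollary 1). In general it can be larger (Example 1).

### 1.1 Prior art

**Estimation at bounded degree.** Mossel, Neeman and Sly (2015) settled the symmetric model with two communities. There, cycle counts give a consistent estimator above the Kesten–Stigum (KS) threshold, and none exists below it. Abbe and Sandon (2018) treat the symmetric model with more communities above the KS threshold. The moment estimators of Bickel, Chen and Levina (2011) are $\sqrt n$-consistent under a linear independence condition, which fails when degrees are equal. We know of no earlier characterization for general $(\pi,Q)$.

**Likelihood methods.** The MLE was analysed for dense graphs by Celisse, Daudin and Pierre (2012), and for degrees much larger than $\log n$ by Bickel et al. (2013). Cerqueira and Leonardi (2020) estimate $q$ when degrees diverge. For other dependent marginal likelihoods, see Jiang (2013) and Fan et al. (2023).

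**Detection.** Weak recovery is possible above the KS threshold (Abbe and Sandon, 2018), and sometimes below it (Banks et al., 2016). Coja-Oghlan et al. (2018) located the threshold in the disassortative symmetric model. Mossel, Sly and Sohn (2024) showed that the SBM is contiguous to an Erdős–Rényi graph below the weak recovery threshold. This rules out learning when *no* two communities can be distinguished. Theorem 2 needs only *one* indistinguishable pair.

**Outline.** Sections 2–4 state the results, and Section 5 discusses their limitations. Sections 6 and 7 contain the main proofs. Auxiliary lemmas are proved in the appendices.

**Notation.** We write $|\cdot|$ for the Euclidean or Frobenius norm, $e_a$ for the point mass at $a$, and $\operatorname{av}_v$ for an average over vertices. The expected degrees are $d_a=(Q\pi)_a$. The Euclidean distance between parameters, minimized over relabellings, is $d(\theta,\theta')$. We set it to $1$ if the numbers of communities differ. The constants $c,C>0$ never depend on $n$.

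## 2. Maximum likelihood

For an integer $K$, let $\Theta_k$ be the set of parameters with $k$ communities such that $\pi_a\ge1/K$ and $1/K\le Q_{ab}\le K$.

**Assumption 1.** The true parameter lies in the relative interior of $\Theta_q$, with $q\ge2$.

Since $K$ is arbitrary, this covers every positive $\pi$ and $Q$. By *density $t$* we mean the model $(\pi,tQ)$.

**Definition 1 (Separation threshold).** For $a\ne b$, let $\psi_{ab}=\mathbf 1_a/\pi_a-\mathbf 1_b/\pi_b$ and
$$\mathrm{Adv}_n^{ab}(t)=\sup_w\ \mathbb E\big|\operatorname{av}_u w_u\psi_{ab}(\sigma_u)\big|.$$
The supremum is over randomized functions $w\in[-1,1]^n$ of the graph at density $t$, which may use $\theta$. Set
$$t_*(\theta)=\inf\Big\{t>0:\ \liminf_n\min_{a\ne b}\mathrm{Adv}_n^{ab}(t)>0\Big\}.$$

Thus $a$ and $b$ are distinguishable if some score has different averages on them. Deleting edges at random shows that $\mathrm{Adv}_n^{ab}$ is nondecreasing in $t$.

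**Theorem 1.** *Suppose that Assumption 1 holds and $t_*(\theta)<1$.*

*(a) If $\hat\theta\in\Theta_q$ satisfies $\log m_{\hat\theta}(G)\ge\sup_{\theta'\in\Theta_q}\log m_{\theta'}(G)-1$, then*
$$d(\hat\theta,\theta)=O_{\mathbb P_\theta}(n^{-1/2}).$$

*(b) If $\hat q$ maximizes $\sup_{\theta'\in\Theta_k}\log m_{\theta'}(G)-k^3\log n$ over $k\le K$, then $\mathbb P_\theta(\hat q=q)\to1$.*

The rate in (a) could not be improved even if the labels were observed.

**Remark 1 (On the proof of Theorem 1).** Most of the edges are used to compute a score for each vertex. Given the scores, the remaining edges behave like a finite mixture of Poisson processes, whose moments identify $\theta$. The scores use the true parameter. This is harmless, because they only serve to build tests, as in Le Cam (1973).

## 3. Impossibility below the threshold

**Theorem 2.** *Suppose that Assumption 1 holds and $t_*(\theta)>1$. There exist a nonzero $\varphi\in\mathbb R^q$, constants $C,h_0>0$ and infinitely many $n$ for which the laws of $G$ satisfy*
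$$d_{\mathrm{TV}}(\mathbb P_\theta,\mathbb P_{\theta_h})\le C|h|\quad\text{for all }|h|\le h_0,\qquad\theta_h=(\pi,\,Q+h\varphi\varphi^\top).$$
*Hence, for every sufficiently small $h\ne0$, no estimator is consistent at both $\theta$ and $\theta_h$.*

**Remark 2 (On the proof of Theorem 2).** The hypothesis says only that a certain squared posterior correlation is $o(1)$. We must improve this to $O(1/n)$, uniformly in $h$. Other communities may be detectable, so there is no explicit null model for a second moment calculation. We instead approximate the posterior locally by a product measure and prove a contraction inequality around that approximation.

## 4. Learning and weak recovery

Replacing the minimum in Definition 1 by a maximum gives the weak recovery threshold $t_w\le t_*$. A partition of $[q]$ is *equitable* if, for each class $A$, the sum $\sum_{b\in A}Q_{ab}\pi_b$ depends only on the class of $a$. It is *discrete* if its classes are singletons. The model is *symmetric* if $\pi$ is uniform and $Q$ has one value on the diagonal and one off it.

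**Corollary 1.** *Let Assumption 1 hold.*

*(i) If the model is symmetric, or if every equitable partition is discrete or has one class, then $t_*=t_w$.*

*(ii) If only the discrete partition is equitable, then $t_*=0$.*

An intermediate equitable partition imposes extra linear constraints on $Q$, so (i) covers almost every model with equal degrees. For these models, one eigenvalue above the KS threshold makes *all* of $(\pi,Q)$ learnable, by the detection theorem of Abbe and Sandon (2018). Part (i) also covers the symmetric models in which $t_w$ is below the KS threshold.

**Example 1 (Detection does not imply learning).** Take uniform labels $(x,y)\in\{\pm1\}^2$ and
$$Q=d\,[1+\lambda xx'+\lambda'(1+xx')yy'],\qquad 0<\lambda<1,\quad 0<2\lambda'<1+\lambda.$$
If $d\lambda^2>1$, then $t_w<1$. Given all the $x$ labels, the $y$ labels form two symmetric two-community models. These are below the KS threshold if $2d\lambda'^2<1+\lambda$. In that case $t_*>1$, by Mossel, Neeman and Sly (2015).

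## 5. Discussion

1. **Boundary cases.** We make no claim when $t_*=1$. Positivity of $Q$ is used throughout, so planted colourings are excluded.
2. **Computation.** We do not settle the computational part of Abbe's question. The MLE is not known to be computable in polynomial time, and it is not expected to be when $t_w$ is below the KS threshold.
3. **Explicit values.** The theorems identify the learning threshold with a recovery threshold for known parameters. They give its numerical value only where the latter is known.

## 6. Proof of Theorem 1 and Corollary 1

### 6.1 Reduction to a seeded model

Fix a density $t$. Let $\mathcal D_\delta$ consist of the graph and the labels of a set of *seeds*, which contains each vertex independently with probability $\delta$. Write $\eta_u$ for the posterior law of $\sigma_u$.

We identify an observation of a label with the law $\mu$ of its posterior, a law on the simplex with mean $\pi$. Write $\mu\preceq\mu'$ for the convex order. By Blackwell's theorem, this means that $\mu$ can be simulated from $\mu'$. The martingale coupling then gives
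$$W_2(\mu,\mu')^2\le\textstyle\int|\eta|^2\,d(\mu'-\mu). \tag{3}$$

The law of $\eta_1$ increases with $\delta$ in this order. Given any subsequence of $n$, pass to a further one along which it converges for rational $\delta$. By (3), it converges to a limit $\nu_\delta$ at every continuity point of the limiting second moment. Call such $\delta$ *regular*, and put $\nu=\lim_{\delta\downarrow0}\nu_\delta$. **All limits below are along this subsequence.**

Let $\mathsf S_\delta\mu=(1-\delta)\mu+\delta\sum_a\pi_a\delta_{e_a}$. Let $\mathsf B_s\mu$ be the observation of a label $a$ through a Poisson process $\{\eta^i\}$ of intensity $s(Q\eta)_a\,\mu(d\eta)$. Its posterior is proportional to
$$\pi_ae^{-sd_a}\textstyle\prod_i(Q\eta^i)_a. \tag{4}$$
The map $\mathsf B_s$ is weakly continuous. By data processing, it is monotone in $s$ and $\mu$.

Define a partition $\mathcal P$ by declaring $a\sim b$ if $(Q\eta)_a=(Q\eta)_b$ on $\operatorname{supp}\nu$. Let $[a]$ be the class of $a$. For a signed measure $w$ on $[q]$, put
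$$\bar w(a)=w([a])\,\pi_a/\pi([a]).$$
Call $w$ *coarse* if $\bar w=w$, and *fine* if $\bar w=0$.

**Neighbourhood expansion.** Consider a graph at density $s$ in which each vertex may independently reveal a *mark*, namely its label or its class. Fix $\ell$. Let $I$ be the set of vertices at distance less than $\ell$ from vertex 1, and $B$ the set at distance $\ell$. Outside an event of probability $O(1/n)$, the edges meeting $I$ form a tree that has at most $\sqrt n$ vertices and avoids vertex 2.

Order the children of each vertex at random, and let $T$ be the resulting plane tree with its marks on $I$. It has $|T|$ vertices, and $i\in I$ has $k_i$ children. Let $\omega_T$ be $\prod_{i\in I}1/k_i!$ times the probability of its pattern of marked vertices. For $|g|\le1$, define
$$\Lambda_T^g(\sigma_B)=\omega_T\sum_{\sigma_I}g(\sigma_I)\prod_{i\in I}\pi(\sigma_i)e^{-sd_{\sigma_i}}\prod_{ij\in T}sQ(\sigma_i,\sigma_j),$$
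summing over labels compatible with the marks. Extend $\Lambda_T^g$ multilinearly, so that each boundary argument is a signed measure.

Let $\tilde\Lambda_T^g$ be the same sum with $\prod_ie^{-sd_{\sigma_i}}$ replaced by the exact probability, given $\sigma$, that the other pairs meeting $I$ are non-edges. Let $\mathcal D^-$ be the data on $I^c$, and $\langle\cdot\rangle$ the posterior given $\mathcal D^-$ in the model on $I^c$ alone. The probability of $T$ with prescribed vertex names and of $\mathcal D^-$, weighted by $g(\sigma_I)g'(\sigma_2)$, is exactly
$$n^{1-|T|}\,\mathbb P(\mathcal D^-)\,\langle\tilde\Lambda_T^g\,g'(\sigma_2)\rangle. \tag{5}$$
With $\hat\pi$ the label frequencies on $I^c$,
$$C^{-|T|}\omega_T\le\Lambda_T^1,\tilde\Lambda_T^1\le C^{|T|}\omega_T,\qquad|\tilde\Lambda_T^g-\Lambda_T^g|\le C^{|T|}\omega_T\big(|\hat\pi-\pi|+n^{-1}\big). \tag{6}$$
For fixed $\ell$ and any $C$, the sum $\sum_TC^{|T|}\prod_i1/k_i!$ is an iterated exponential, hence finite.

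Finally, let the $v_b$ be independent uniform vertices and $\sigma'$ a second posterior sample. For any functions $u_b$,
$$\mathbb E_v\Big\langle\prod_bu_b(v_b,\sigma)\Big\rangle^2=\Big\langle\prod_b\operatorname{av}_vu_b(v,\sigma)u_b(v,\sigma')\Big\rangle. \tag{7}$$

### 6.2 Auxiliary lemmas for Theorem 1

These lemmas are proved in Appendix A. Lemma 1(b) is the pinning inequality of Montanari (2008). Lemma 2 uses the blowing-up method (see Marton, 1986). Lemma 3 is a cavity argument in the manner of Coja-Oghlan et al. (2018).

**Lemma 1.** *(a) Let $F$ be a function of the labels, edges and seed indicators that is 1-Lipschitz in Hamming distance. Then $\mathbb P(|F-\mathbb EF|>nr)\le2e^{-cnr^2}$ for $r\le1$. The same holds for functions of independent edges with expected number $O(n)$.*

*(b) Let $X_u$ be the indicator vector of the cell of $\sigma_u$ in a fixed partition. If the data reveal each $X_v$ independently with probability $\beta$, then*
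$$\int_0^1\sum_v\mathbb E|\operatorname{Cov}(X_u,X_v\mid\text{data})|^2\,d\beta\le1.$$

Call data *$\delta$-simulable* if a randomized function of $\mathcal D_\delta$ reproduces their joint law with $\sigma$, up to total variation $n^{-2}$. For $\tau$ in a fixed finite alphabet, let $\mathcal J(\mu)$ be the set of joint laws of $(\sigma,\tau)$ that can be simulated from the observation $\mu$. This set is compact and convex.

**Lemma 2.** *Let $\varepsilon>0$ and $\delta<\delta_1$, with $\delta_1$ regular. Uniformly over $\delta$-simulable data and randomized functions $(\tau_u)$ of them, the following hold with probability $1-O(n^{-2})$.*

*(a) The empirical law of the pairs $(\sigma_u,\tau_u)$ is within $\varepsilon$ of $\mathcal J(\nu_{\delta_1})$.*

*(b) The empirical law of the posterior marginals is within $W_2$ distance $\varepsilon$ of $\{\mu:\mu\preceq\nu_{\delta_1}\}$.*

*If $\delta$ is small enough in terms of $\varepsilon$ and the alphabet, $\nu_{\delta_1}$ may be replaced by $\nu$.*

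**Lemma 3.** *Let $\delta$ be regular, and consider $\mathcal D_\delta$.*

*(a) The empirical law of the $\eta_u$ tends to $\nu_\delta$ in probability, and $\mathbb E\operatorname{av}_{u,v}|\operatorname{Cov}(e_{\sigma_u},e_{\sigma_v}\mid\mathcal D_\delta)|^2\to0$. This remains true if a fixed number of vertices is deleted.*

*(b) The tree $T$ and the posterior of $\sigma_I$ converge in law to those of the seeded Galton–Watson tree with independent observations $\nu_\delta$ at depth $\ell$. In particular, $\nu_\delta=\mathsf S_\delta\mathsf B_t\nu_\delta$ and $\nu=\mathsf B_t\nu$.*

**Lemma 4.** *The law $\nu$ is supported on coarse measures, and $\mathcal P$ is equitable. If $a\ne b$ and $a\sim b$, then $\mathrm{Adv}_n^{ab}(t)\to0$.*

For a parameter $\theta'$ with at most $q$ communities and numbers $\xi_a\in[0,1]$, put
$$M_k=\sum_a\pi'_a\xi_a^k\quad(0\le k<2q),\qquad M_{jk}=\sum_{a,b}\pi'_a\pi'_bQ'_{ab}\xi_a^j\xi_b^k\quad(0\le j,k<q).$$
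Collect these in a vector $M(\theta',\xi)$. Call $\xi$ *$\gamma$-separated* if its entries differ pairwise by at least $\gamma$.

**Lemma 5.** *For $\gamma>0$ there is $c>0$ such that the following hold for every $\gamma$-separated $\xi\in[0,1]^q$, every $\theta'\in\bigcup_{k\le q}\Theta_k$ and every $\xi'$. First,*
$$|M(\theta,\xi)-M(\theta',\xi')|\ge c\,d(\theta,\theta').$$
*Second, if $\theta'=\theta$ and the moments $(M_k)$ differ by at most $c$, then $\xi'$ is $\gamma/2$-separated.*

### 6.3 Construction of tests

**Proposition 1.** *Suppose that $\mathcal P$ is discrete and $t'>t$.*

*(a) We have $\liminf_n\min_{a\ne b}\mathrm{Adv}_n^{ab}(t')>0$.*

*(b) If $t'=1$, there are events $E_x$, $x\ge1$, determined by $G$ and independent randomness, with $\mathbb P_\theta(E_x^c)\le Ce^{-cx^2}+o(1)$. Moreover,*
$$\mathbb P_{\theta'}(E_x)\le Ce^{-cn\,d(\theta,\theta')^2}$$
*whenever $\theta'\in\bigcup_{k\le q}\Theta_k$ and $d(\theta,\theta')\ge Cx/\sqrt n$.*

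*Proof.* Put $\epsilon=(t'-t)/3$. Assign the edges independently to layers $G_0,G_1,G_2,G_3$ with probabilities proportional to $t,\epsilon,\epsilon,\epsilon$.

*Step 1: moment statistics.* Work under any $\theta'$ as in Lemma 5. Given $\sigma$ and the earlier layers, a layer $G_i$ with $i\ge1$ has independent edges. Outside an event of probability $e^{-cn}$, the earlier layers have $O(n)$ edges. The edge probabilities of $G_i$ then differ from $\epsilon Q'(\sigma_u,\sigma_v)/n$ by $O(1)$ in total.

For $z\in[0,1]^n$ determined by the earlier layers, define
$$y_u^k=\prod_{v:\,uv\in G_i}\Big(1-\frac{kz_v}{2q}\Big),\qquad\xi_a(z)=\exp\Big(-\frac{\epsilon}{2q}\operatorname{av}_vQ'(a,\sigma_v)z_v\Big).$$
The variable $Y_a^k=\operatorname{av}_u\mathbf 1\{\sigma_u=a\}y_u^k$ changes by at most $2/n$ per edge. Its conditional mean is $\xi_a(z)^k$ times the frequency of label $a$, up to $O(1/n)$.

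Put $\hat M_k=\operatorname{av}_uy_u^k$, and put $\hat M_{jk}=(\epsilon n)^{-1}\sum y_u^jy_v^k$, summing over ordered edges $(u,v)$ of $G_{i+1}$. The conditional mean of $\hat M_{jk}$ is $\sum_{a,b}Q'_{ab}Y_a^jY_b^k+O(1/n)$. Lemma 1(a) therefore gives, for $r\le1$,
$$\mathbb P_{\theta'}\Big(\max_{a,k}|Y_a^k-\pi'_a\xi_a(z)^k|+|\hat M-M(\theta',\xi(z))|>r\Big)\le Ce^{-cnr^2}. \tag{8}$$

*Step 2: a list of scores.* The functions $(Q\eta)_a$ are distinct on $\operatorname{supp}\nu$. So there is a continuous $g$ with values in $[0,1]$ for which the numbers $\int(Q\eta)_a\,g\,d\nu$ are distinct.

Compute $z_v=g(\eta_v)$ from $G_0$ and seeds. By Lemma 3(a), there is $\gamma>0$ such that, for every small regular $\delta$, the vector $\xi(z)$ is $2\gamma$-separated with $\mathbb P_\theta$-probability $1-o(1)$. To dispense with the seeds, draw the seed set and try all its labellings. With probability $1-o(1)$, this produces from $G_0$ a list of at most $q^{2\delta n}$ scores containing such a $z$.

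*Step 3: selection.* Compute $(\hat M_k)$ from $G_1$ for every score in the list. Select one for which this vector is within $r_0$ of the moments $(M_k)$ of $(\theta,\xi)$ for some $2\gamma$-separated $\xi$. If there is none, take $z=0$.

Choose $r_0$ by Lemma 5. Then choose $\delta$ so small that (8), with $r=r_0$, survives a union bound over the list. The selected $\xi(z)$ is $\gamma$-separated with $\mathbb P_\theta$-probability $1-o(1)$.

*Step 4: conclusion.* Apply Step 1 to the selected $z$, using $G_2$ and $G_3$. By (8), the score $w=y^1$ proves (a). For (b), let $E_x$ be the event that $\hat M$ is within $x/\sqrt n$ of $\{M(\theta,\xi):\xi\text{ is }\gamma\text{-separated}\}$. Both bounds follow from (8) and Lemma 5. ∎

### 6.4 Proof of Theorem 1

Take $t\in(t_*,1)$. It suffices to prove the claims along the subsequences of Section 6.1. By Lemma 4, $\mathcal P$ is discrete.

The log-likelihood of $(\sigma,G)$ is concave in $(\pi,Q)$. Let $S$ be its gradient at $\theta'$, projected onto the directions tangent to $\Theta_k$. The $\pi$ coordinates of $S$ are sums of $n$ independent, bounded, centred terms. Given $\sigma$, the $Q$ coordinates are sums of independent, bounded, centred terms with total variance $O(n)$. Hence $\mathbb E_{\theta'}e^{2|S|/\sqrt n}\le C$.

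Let $U$ be the ball of radius $n^{-1/2}$ about $\theta'$ in $\Theta_k$. By concavity,
$$\sup_{\theta''\in U}m_{\theta''}(G)\le m_{\theta'}(G)\,\mathbb E_{\theta'}\big[e^{|S|/\sqrt n}\mid G\big].$$
A change of measure and Cauchy–Schwarz give, for any randomized event $E$ and any $L>0$,
$$\mathbb P_\theta\Big(E,\ \sup_Um_{\theta''}\ge Lm_\theta\Big)\le CL^{-1}\,\mathbb P_{\theta'}(E)^{1/2}. \tag{9}$$

Cover $\Theta_q$ by such balls, with $n^{-1/2}$-separated centres. At most $Cj^{q^2}$ centres satisfy $d(\theta,\theta')\le j/\sqrt n$. Sum (9), with $E=E_x$ and $L=e^{-1}$, over the centres at distance at least $Cx/\sqrt n$. This gives
$$\mathbb P_\theta\big(d(\hat\theta,\theta)>(Cx+1)/\sqrt n\big)\le Ce^{-cx^2}+o(1),$$
which proves (a).

For (b), note that $Cn^{k^2/2}$ balls cover $\Theta_k$, and apply (9) with $L=n^{k^3-q^3}$. If $k>q$, then $L\ge n^{k^2}$, and we take $E$ to be the whole space. If $k<q$, we take $E=E_x$, for which $\mathbb P_{\theta'}(E)\le Ce^{-cn}$. Let $n\to\infty$ and then $x\to\infty$. ∎

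### 6.5 Proof of Corollary 1

In the symmetric model, $\mathrm{Adv}_n^{ab}$ does not depend on the pair. In the other case of (i), take $t>t_w$. By Lemma 4, $\mathcal P$ is equitable and has at least two classes, so it is discrete. In (ii), it is discrete for every $t>0$. Since the initial subsequence was arbitrary, Proposition 1(a) gives $t_*\le t$ in both cases. ∎

## 7. Proof of Theorem 2

Fix $1<s<t<t'<t_*$. Apply Section 6.1, at density $t$, to a subsequence along which $\min_{a\ne b}\mathrm{Adv}_n^{ab}(t')\to0$. By Proposition 1(a), $\mathcal P$ is not discrete.

Put $\varphi_a(c)=(e_c-\bar e_c)(a)$. The function $\varphi_a$ is bounded by 1, is supported on $[a]$, and integrates to zero against coarse measures. Choose $\varphi=\varphi_a\ne0$ and let $Q_h=Q+h\varphi\varphi^\top$. The matrices $Q_h$ and $Q$ agree on coarse measures.

In this section, $\mathcal D$ consists of a graph with parameter $(\pi,sQ_h)$ in which each vertex reveals its class with probability $\beta$. Define
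$$\Phi=\sum_{a,a'}\mathbb E\Big(\mathbb E\big[\varphi_a(\sigma_1)\varphi_{a'}(\sigma_2)\mid\mathcal D,[\sigma_1]\big]\Big)^2.$$
We use the neighbourhood expansion for this model, with the root always marked and with $\varphi_a$ evaluated at the root. Since $\mathcal P$ is equitable, summing out labels from the leaves upwards turns coarse measures into coarse measures. Therefore
$$\Lambda_T^{\varphi_a}=0\quad\text{when all its arguments are coarse.} \tag{10}$$

### 7.1 Auxiliary lemma for Theorem 2

Let $\mu$ be a law on coarse probability vectors. Define $\bar{\mathsf S}_\delta\mu$ as follows: draw $\eta\sim\mu$, and with probability $\delta$ draw a class $A$ from $\eta$ and replace $\eta$ by $\pi(\cdot\mid A)$. Put
$$\rho_T(\mu)=\sum_{a,c}\sum_{b\in B}\mathbb E\,\frac{\Lambda_T^{\varphi_a}(e_c-\bar e_c;\zeta)^2}{\Lambda_T^1(\pi;\zeta)}.$$
Here the first argument is placed at $b$, and the other arguments $\zeta$ are independent with law $\bar{\mathsf S}_\delta\mu$. The ratio is convex in each of them, so $\rho_T$ is monotone for $\preceq$.

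The next lemma is a Kesten–Stigum stability condition for the fine directions. It is proved in Appendix B.

**Lemma 6.** *There is $\delta>0$ such that $r_\ell:=\sum_T\rho_T(\nu)$, evaluated at $h=\beta=0$, tends to zero as $\ell\to\infty$.*

### 7.2 The correlation bound

**Proposition 2.** *There are $C,h_0>0$ such that $\Phi\le C/n$ for $\beta=0$, $|h|\le h_0$ and all large $n$ in the subsequence.*

*Proof.* Fix $\delta$ from Lemma 6. We will choose $\ell$, then a small $\varepsilon$, and then $h_0$ and $\beta_0$. Throughout, $|h|\le h_0$ and $\beta\le\beta_0$.

*Step 1: simulation.* For any $\delta'>0$, the data $\mathcal D$ are $\delta'$-simulable if $h_0$ and $\beta_0$ are small. Indeed, $sQ_h$ is $s(1-C|h|)Q$ plus a matrix with nonnegative entries of size $O(|h|)$. The first part is obtained by thinning. For the second, draw candidate pairs with probability $C'|h|/n$ and accept them according to their labels.

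The endpoints of the candidates and the marked vertices form an exchangeable set. Except with exponentially small probability, it has at most $\delta'n/2$ elements and can be coupled to lie among the seeds. Thus the last part of Lemma 2 applies to $\mathcal D^-$.

*Step 2: setup.* Fix $a,a'$ and $T$. Let $(v_b)_{b\in B}$ be independent uniform vertices of $I^c$, and put
$$N=\langle\tilde\Lambda_T^{\varphi_a}\varphi_{a'}(\sigma_2)\rangle,\qquad Z=\langle\tilde\Lambda_T^1\rangle.$$
Sum (5) over vertex names. Allowing repeated boundary names only adds nonnegative terms, so
$$\Phi\le O(1/n)+\sum_{a,a'}\sum_{|T|\le\sqrt n}\mathbb E[N^2/Z]. \tag{11}$$

Let $\eta_v$ now denote the posterior marginals given $\mathcal D^-$. Decompose
$$e_{\sigma_v}=\bar\eta_v+c_v+p_v,\qquad c_v=\bar e_{\sigma_v}-\bar\eta_v,\qquad p_v=e_{\sigma_v}-\bar e_{\sigma_v}. \tag{12}$$
The first two terms are coarse, and the third is fine. With primes referring to a second posterior sample, let
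$$R_{\rm f}=\max_j|\operatorname{av}_vp_v(j)p'_v(j)|,\qquad R_{\rm c}=\max_j|\operatorname{av}_vc_v(j)c'_v(j)|.$$
Also let $f_v=\langle p_v\,\varphi_{a'}(\sigma_2)\rangle$ and $\Gamma=\operatorname{av}_v\sum_jf_v(j)^2/\bar\eta_v(j)$, with $0/0=0$.

The number $f_v(j)$ equals $\eta_v([j])$ times the mean of $\varphi_j(\sigma_v)\varphi_{a'}(\sigma_2)$ given $\mathcal D^-$ and $[\sigma_v]=[j]$. Since $\mathcal D^-$ is part of $\mathcal D$, Jensen's inequality and exchangeability give the first two bounds in
$$\mathbb E\Gamma\le C(\Phi+1/n),\qquad\mathbb E\langle R_{\rm f}^2\rangle\le C(\Phi+1/n),\qquad\mathbb E|\operatorname{av}_vf_v|^2\le C/n. \tag{13}$$
The third holds because the $p_v$ are independent and centred under the prior.

Put $\Xi=\mathbb E\langle R_{\rm c}^2\rangle$. Lemma 1(b) gives $\int_0^1\Xi\,d\beta\le C/n$. Every law in $\mathcal J(\nu)$ has coarse posteriors, so Lemma 2(a) with $\tau=\sigma'$ gives $\mathbb P(R_{\rm f}>\varepsilon)=O(n^{-2})$.

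Call $\mathcal D^-$ *good* if $\langle|\hat\pi-\pi|+R_{\rm f}+R_{\rm c}\rangle\le4\varepsilon$ and the empirical law $\mu$ of the $\bar\eta_v$ is within $\varepsilon$ of $\{\mu':\mu'\preceq\nu\}$. By Lemma 2(b) and Markov's inequality, this fails with probability at most $C_\varepsilon(n^{-1}+\Xi)$.

Call a term *negligible* if its expectation is at most
$$C^{|T|}\omega_T\big[\sqrt\varepsilon\,\Phi+C_\varepsilon(n^{-1}+\Xi)\big],$$
with $C$ independent of $\varepsilon$ and $T$. Since $|N|\le Z$, data that are not good contribute a negligible term to (11).

*Step 3: the numerator.* Let $\bar N=\sum_b\Lambda_T^{\varphi_a}(f_{v_b};\bar\eta)$, where $f_{v_b}$ is placed at $b$ and $\bar\eta_{v_{b'}}$ at each $b'\ne b$. Replace $\tilde\Lambda$ by $\Lambda$ in $N$ using (6), and expand using (12).

By (10), terms without a factor $p$ vanish. Terms with one factor $p$ and no factor $c$ sum to $\bar N$. Every other term contains a factor $p$ and a further factor $p$ or $c$. Apply (7), treating vertex 2 as one more uniform vertex. This gives
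$$\mathbb E(N-\bar N)^2\le C^{|T|}\omega_T^2\big(n^{-1}+\mathbb E\langle R_{\rm f}^2(R_{\rm f}+R_{\rm c})\rangle\big).$$
The last expectation is at most
$$2\varepsilon\,\mathbb E\langle R_{\rm f}^2\rangle+2\mathbb P(R_{\rm f}>\varepsilon)+2\Xi/\varepsilon^2.$$
By (6) and (13), $(N-\bar N)^2/Z$ is negligible.

*Step 4: the denominator.* Fix good data and put $\bar Z=\Lambda_T^1(\bar\eta)$. Removing the factor for the edge at one boundary vertex $b$ changes $Z$ and $\bar Z$ by factors bounded independently of $T$.

After this removal, (6), (7) and (12) show that the two quantities differ by at most $C^{|T|}\omega_T\sqrt\varepsilon$ in mean over the other boundary vertices, whatever $v_b$ is. So there is a constant $C_0$, independent of $T$, with
$$\mathbb P_v(Z<\bar Z/C_0\mid v_b)\le C^{|T|}\sqrt\varepsilon.$$
Also $\bar N^2/Z\le C^{|T|}\omega_T\sum_b|f_{v_b}|^2$ and $\operatorname{av}_v|f_v|^2\le\Gamma$. Hence $\bar N^2/Z$ is at most $C_0\bar N^2/\bar Z$ plus a negligible term.

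*Step 5: the main term.* Keep the good data fixed. Put a finite measure on $(\sigma_I,\sigma_B,(v_b))$ by multiplying the summand of $\Lambda_T^1$ by $\prod_b\bar\eta_{v_b}(\sigma_b)/|I^c|$. Add independent Bernoulli$(\delta)$ variables $\chi_b$. Write $u(v,j)=f_v(j)/\bar\eta_v(j)$. Under this measure,
$$\frac{\bar N}{\bar Z}=\mathbb E\Big[\varphi_a(\sigma_1)\,\delta^{-1}\sum_b\chi_bu(v_b,\sigma_b)\ \Big|\ (v_b)\Big],$$
and $\mathbb E_v[\bar N^2/\bar Z]$ is the integral of the square of this expression.

By Jensen's inequality, we may also condition on the $\chi_b$ and on $[\sigma_b]$ for every $b$ with $\chi_b=1$. The conditional expectation becomes
$$\delta^{-1}\sum_b\chi_b\sum_{j\in[\sigma_b]}u(v_b,j)H_b(j),\qquad H_b(j)=\frac{\pi_j\Lambda_T^{\varphi_a}(e_j-\bar e_j;\zeta)}{\Lambda_T^1(\pi\mathbf 1_{[j]};\zeta)}.$$
Here $\zeta_{b'}$ equals $\bar\eta_{v_{b'}}$ if $\chi_{b'}=0$, and $\pi(\cdot\mid[\sigma_{b'}])$ otherwise. We used (10) to subtract $\bar e_j$.

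The coefficients satisfy $|H_b|\le1$ and do not depend on the names $v_{b'}$ with $\chi_{b'}=1$. Given the rest of the conditioning, those names are independent, with probabilities proportional to $\bar\eta_v([\sigma_{b'}])$. Thus $u(v_b,j)$ has conditional mean $\operatorname{av}_vf_v(j)/\operatorname{av}_v\bar\eta_v(j)$. Its conditional second moment is at most $C\Gamma$, because $\operatorname{av}_v\bar\eta_v\ge\pi/2$ on good data.

Now expand the square. The terms with $b\ne b'$ are negligible by the last bound in (13). In the diagonal term for $b$, the event $\{\chi_b=1,\ [\sigma_b]=[j]\}$ carries density at most $C\delta\,\Lambda_T^1(\pi\mathbf 1_{[j]};\zeta)$ with respect to independent $\zeta_{b'}\sim\bar{\mathsf S}_\delta\mu$. Moreover, $\Lambda_T^1(\pi\mathbf 1_{[j]};\zeta)\ge c\,\Lambda_T^1(\pi;\zeta)$. The diagonal terms therefore sum to at most $C\delta^{-1}\Gamma\rho_T(\mu)$, with $C$ independent of $T$.

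*Step 6: contraction.* Let $\rho_T^*$ be the supremum of $\rho_T(\mu)$ over good $\mu$, $|h|\le h_0$ and $\beta\le\beta_0$. Continuity, monotonicity and dominated convergence give $\limsup\sum_T\rho_T^*\le r_\ell$ as $\varepsilon,h_0,\beta_0\to0$. Steps 2–5 show that
$$\Phi\le\Big(C_1\delta^{-1}\sum_T\rho_T^*+C_\ell\sqrt\varepsilon\Big)\Phi+\mathcal E(\beta),\qquad\int_0^{\beta_0}\mathcal E(\beta)\,d\beta\le\frac{C_{\ell,\varepsilon}}n,$$
where $C_1$ does not depend on $\ell$.

By Lemma 6, choose $\ell$ with $C_1r_\ell/\delta<1/4$. Then choose $\varepsilon,h_0,\beta_0$ so that the bracket is at most $1/2$. It follows that $\int_0^{\beta_0}\Phi\,d\beta\le C/n$. Since $\Phi$ is nondecreasing in $\beta$, the proposition follows. ∎

### 7.3 Completion of the proof

Let $\Psi\in[0,1]$ be a function of the graph at density 1. That graph is obtained from a graph $G$ at density $s$ by keeping each edge with probability $1/s$. Let $\tilde\Psi(G)$ be the mean of $\Psi$ over this thinning, and put $D_e=\tilde\Psi(G\cup e)-\tilde\Psi(G\setminus e)$.

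Bessel's inequality for the thinning variables gives $\sum_{e\in G}D_e^2\le1/(s-1)$. Given the labels and the other edges, $e$ is present with probability at least $c/n$. Hence $\sum_e\mathbb ED_e^2\le Cn$, where the sum is over all pairs. By Cauchy–Schwarz and Proposition 2,
$$\Big|\frac d{dh}\mathbb E_{\theta_h}\Psi\Big|=\frac sn\Big|\sum_{u<v}\mathbb E\big[\mathbb E[\varphi(\sigma_u)\varphi(\sigma_v)\mid G]\,D_{uv}\big]\Big|\le\frac sn\,(n^2\Phi)^{1/2}(Cn)^{1/2}\le C.$$
Integrating in $h$ gives the total variation bound. For small $h\ne0$, we have $d(\theta,\theta_h)>0$ and $C|h|<1$. An estimator consistent at both parameters would force the total variation distance to tend to 1. ∎

## Appendix A. Proof of results from Section 6

**Proof of Lemma 1.** (a) Given the labels and seeds, expose the edges one at a time. The martingale increments are bounded by 1 and have total conditional variance $O(n)$. Changing one label or seed indicator changes the conditional mean of $F$ by $O(1)$, as one sees by coupling the incident edges. Hence $\mathbb Ee^{\lambda(F-\mathbb EF)}\le e^{Cn\lambda^2}$ for $|\lambda|\le1$.

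(b) Let $F(\beta)=\mathbb E|\mathbb E[X_u\mid\text{data}]|^2\in[0,1]$. Then
$$(1-\beta)F'(\beta)=\sum_v\mathbb E\big|\mathbb E[X_u\mid\text{data},X_v]-\mathbb E[X_u\mid\text{data}]\big|^2.$$
Each summand is at least $\mathbb E|\operatorname{Cov}(X_u,X_v\mid\text{data})|^2$. Integrate in $\beta$. ∎

**Proof of Lemma 2.** (a) We may assume that $\tau$ is a deterministic function of $\mathcal D_\delta$. Suppose that the failure probability exceeds $n^{-2}$ infinitely often. By pigeonholing and compactness, there are a further subsequence and a law $J\notin\mathcal J(\nu_{\delta_1})$ such that the empirical law is $J+o(1)$ on an event of probability at least $n^{-3}$.

Apply Lemma 1(a) to the Hamming distance from that event. With probability $1-o(1)$, this distance is at most $n^{2/3}$. List the values of $\tau$ on all data within $O(n^{2/3})$ changes of $\mathcal D_\delta$. The list has size $e^{o(n)}$, and with probability $1-o(1)$ some member has empirical law $J+o(1)$ jointly with the true $\sigma$.

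Now add independent seeds to reach the rate $\delta_1$. By Hoeffding's inequality, they estimate the empirical laws of all members simultaneously. So from $\mathcal D_{\delta_1}$ we can select $\hat\tau$ whose empirical law tends to $J$ in probability. For uniform $u$, the law of $(\sigma_u,\hat\tau_u)$ then tends to $J$. Therefore $J\in\mathcal J(\nu_{\delta_1})$, a contradiction.

(b) Divide the simplex into convex cells of diameter at most $\varepsilon/2$, and let $\tau_u$ be the cell containing $\eta_u$. Let $J$ be the posterior expectation of the empirical law of $(\sigma_u,\tau_u)$. The law of the posterior of $\sigma$ given $\tau$ under $J$ is within $\varepsilon/2$ of the empirical law of the $\eta_u$.

By (a), Markov's inequality and convexity, $J$ is within any fixed distance of $\mathcal J(\nu_{\delta_1})$ with probability $1-O(n^{-2})$. The law of the posterior is a continuous function of $J$, which proves (b). The last assertion follows from compactness and $\nu_{\delta_1}\to\nu$. ∎

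**Proof of Lemma 3.** (a) Delete $k$ vertices, and let $\delta'<\delta$. The remaining data simulate $\mathcal D_{\delta'}$ up to an error $o(1)$. To see this, generate the $k$ labels afresh. Their edges can be generated from the labels of $O_{\mathbb P}(1)$ uniformly placed candidate neighbours, which we take from the surplus seeds. By regularity and (3), the law of a posterior marginal still tends to $\nu_\delta$.

Revealing one more uniform vertex is dominated in the same way by any increase in $\delta$. It therefore changes $\mathbb E|\eta_u|^2$ by $o(1)$. As in Lemma 1(b), this proves the covariance claim.

By Lemma 2(b) and regularity, any limit in law of the empirical law is a random $\mu\preceq\nu_\delta$. Its average is $\nu_\delta$, so (3) forces $\mu=\nu_\delta$ almost surely.

(b) Fix $T$ and write $e_{\sigma_v}=\eta_v+(e_{\sigma_v}-\eta_v)$. By (6), (7) and part (a), $\langle\tilde\Lambda_T^g\rangle-\Lambda_T^g((\eta_{v_b})_b)\to0$ in probability. The $\eta_{v_b}$ are asymptotically independent with law $\nu_\delta$. Substituting in (5) gives the weights of the stated tree model, which sum to one over $T$. The case $\ell=1$ is the fixed point equation for $\nu_\delta$. Let $\delta\downarrow0$ to obtain the one for $\nu$. ∎

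**Proof of Lemma 4.** The function $d=\int Q\eta\,d\nu$ is constant on classes. Since $\nu=\mathsf B_t\nu$, the support of $\nu$ is the closure of the normalized vectors (4) with $\eta^i\in\operatorname{supp}\nu$. These vectors are coarse.

The products in (4) span a unital algebra that separates the classes. Hence $\operatorname{supp}\nu$ spans all coarse measures. By the definition of $\mathcal P$, the matrix $Q$ maps coarse measures to functions that are constant on classes. This is equitability.

Let $a\sim b$. Expanding the square in Definition 1 gives
$$\mathrm{Adv}_n^{ab}(t)^2\le C/n+C\,\mathbb E\big|\mathbb E[\psi_{ab}(\sigma_1)\mid G,\sigma_2]\big|.$$
By exchangeability, a random seed can take the place of vertex 2. So the limit superior is at most $C\int|\eta(\psi_{ab})|\,d\nu_\delta$ for every regular $\delta$. This tends to zero with $\delta$, because $\psi_{ab}$ integrates to zero against coarse measures. ∎

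**Proof of Lemma 5.** Two measures with at most $q$ atoms and equal moments of orders $0,\dots,2q-1$ coincide, by the Vandermonde determinant. When the $\xi_a$ are distinct, $(M_{jk})$ then determines $Q$, again by inverting a Vandermonde matrix. So equal moments imply equal parameters up to relabelling.

The Jacobian of $(\pi,\xi)\mapsto(M_k)$ is a confluent Vandermonde matrix times an invertible diagonal matrix. The full Jacobian is block triangular, and hence invertible. The inverse function theorem gives the first claim locally. Compactness extends it to all $(\theta',\xi')$, uniformly in $\xi$, and also gives the second claim. ∎

## Appendix B. Proof of results from Section 7

**Proof of Lemma 6.**

*Step 1: two growth rates.* Let $\eta^i$ be independent with law $\mu$. Put $W_i=s\operatorname{diag}(\eta^i)Q$ and $W=W_1\cdots W_\ell$. Write $\|W\|_1$ for the sum of the entries and $\wedge^2W$ for the matrix of $2\times2$ minors.

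If $\mu$ is supported on coarse measures, then $W$ preserves both the coarse and the fine subspace, by equitability and the symmetry of $Q$. In that case let $W_{\rm f}$ be its restriction to the fine subspace. Define
$$\kappa_\ell=\mathbb E\frac{|\wedge^2W|^2}{\|W\|_1^3},\qquad\kappa_\ell^{\rm f}=\mathbb E\frac{|W_{\rm f}|^2}{\|W\|_1}.$$
The column sums of $W$ agree up to a factor $K^2$. Hence $\|WW'\|_1\asymp\|W\|_1\|W'\|_1$, with constants independent of the lengths of the products. Both sequences are therefore submultiplicative up to a constant, and their $\ell$-th roots have limits $\alpha(\mu,s)$ and $\alpha_{\rm f}(\mu,s)$.

These limits are weakly continuous in $\mu$. Indeed, let
$$L_\ell=\mathbb E\big[(\wedge^2W)\otimes(\wedge^2W)/\|W\|_1^3\big].$$
For a random matrix $Y$ of fixed size, $|\mathbb E\,Y\otimes Y|\asymp\mathbb E|Y|^2$. Since $\wedge^2$ is multiplicative, $|L_\ell^k|$ agrees with $\kappa_{k\ell}$ up to a factor $C^k$. So $\alpha^\ell$ agrees with the spectral radius of $L_\ell$ up to a factor $C$. This exhibits $\alpha$ as a uniform limit of continuous functions. The same argument applies to $\alpha_{\rm f}$.

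For coarse $\mu$ and fine $w$, the vectors $W\pi$ and $Ww$ lie in fixed complementary subspaces. Thus $|W\pi\wedge Ww|\ge c\|W\|_1|Ww|$. Together with homogeneity, this gives
$$\alpha_{\rm f}(\mu,s)=\frac st\,\alpha_{\rm f}(\mu,t)\le\frac st\,\alpha(\mu,t). \tag{14}$$

*Step 2: $\alpha(\nu,t)\le1$.* By Lemma 1(b) and Fatou's lemma, for almost every $\delta$,
$$\liminf_n\sum_v\mathbb E|\operatorname{Cov}(e_{\sigma_1},e_{\sigma_v}\mid\mathcal D_\delta)|^2<\infty.$$
Take such a regular $\delta$. By Lemma 3(b), the corresponding sum over depth $\ell$ of the limiting tree is bounded in $\ell$.

Consider a path of length $\ell$ from the root. By the Poisson Palm formula and $\nu_\delta=\mathsf S_\delta\mathsf B_t\nu_\delta$, the side observations at its vertices are independent copies of the observation $\nu_\delta$, given the labels. The sum over depth $\ell$ therefore equals
$$t^\ell\,\mathbb E\big[\|P\|_1|V|^2\big],\qquad P=\operatorname{diag}(\eta^0)\,Q\operatorname{diag}(\eta^1)\cdots Q\operatorname{diag}(\eta^\ell).$$
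Here the $\eta^i$ are independent with law $\nu_\delta$, and $V$ is the cross-covariance matrix of the joint law $P/\|P\|_1$.

That joint law is $V$ plus a rank one matrix, so $|\wedge^2P|\le C\|P\|_1^2|V|$. Since $t^{\ell+1}PQ$ is a product of $\ell+1$ matrices $W_i$ at density $t$, the sequence $\kappa_{\ell+1}$ is bounded. Hence $\alpha(\nu_\delta,t)\le1$, and continuity gives $\alpha(\nu,t)\le1$.

*Step 3: conclusion.* Let $\bar\nu_\delta$ be the image of $\nu_\delta$ under $\eta\mapsto\bar\eta$. It tends to $\nu$. By (14), Step 2 and continuity, we can fix a regular $\delta>0$ with $\alpha_{\rm f}(\bar\nu_\delta,s)<1$.

In $r_\ell$, sum over the subtrees hanging off the path from the root to $b$. The ratio defining $\rho_T$ is homogeneous of degree one in the unnormalized side measure at each path vertex. The sum therefore replaces the side measure at depth $i$ by an independent posterior with law
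$$\mu_i=\mathsf B_s^{\ell-i}\bar{\mathsf S}_\delta\nu.$$
The root and its mark cost a constant factor. Thus $r_\ell\le C\,\mathbb E[|W_{\rm f}|^2/\|W\|_1]$, where $W=W_1\cdots W_{\ell-1}$ and $\eta^i\sim\mu_i$.

Now $\bar{\mathsf S}_\delta\nu\preceq\mathsf S_\delta\mathsf B_t\nu\preceq\nu_\delta$. Also, $\mu\preceq\nu_\delta$ implies $\mathsf B_s\mu\preceq\mathsf B_t\nu_\delta\preceq\nu_\delta$. So $\mu_i\preceq\nu_\delta$ for all $i$. Each $\mu_i$ is supported on coarse measures and the bar map is linear, so in fact $\mu_i\preceq\bar\nu_\delta$.

The ratio $|W_{\rm f}|^2/\|W\|_1$ is convex in each $\eta^i$. Hence $r_\ell$ is at most $C\kappa_{\ell-1}^{\rm f}$, evaluated at $(\bar\nu_\delta,s)$, and this tends to zero. ∎
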